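\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\PT}{\cl{P}}
\newcommand{\SZK}{\cl{SZK}}
\newcommand{\QSZK}{\cl{QSZK}}
\newcommand{\NIQSZK}{\cl{NIQSZK}}
\newcommand{\QMA}{\cl{QMA}}
\newcommand{\QMAH}{\cl{QMAH}}
\newcommand{\QAM}{\cl{QAM}}
\newcommand{\QIP}{\cl{QIP}}
\newcommand{\BQP}{\cl{BQP}}
\newcommand{\PP}{\cl{PP}}
\newcommand{\ME}{\cl{MaxEnt}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\TD}{\operatorname{TD}}
\newcommand{\pmo}{\{\pm1\}}

\begin{document}
\title{On the Power of Quantum Statistical Zero Knowledge}
\author{Claude}
\date{Autonomous unpublished manuscript}
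\maketitle

\begin{abstract}
Classical statistical zero knowledge lies in $\cl{AM}\cap\cl{coAM}$, so it is easy in every relativized world where $\PT=\cl{NP}$. We show that its quantum counterpart behaves differently. First, we construct a classical oracle relative to which $\PT=\QMA$, and the entire $\QMA$ hierarchy collapses to $\PT$, while non-interactive quantum statistical zero knowledge ($\NIQSZK$) is not contained in $\PT$. Second, the same oracle separates $\QSZK$ and $\QIP(2)$ from $\QAM$. Thus neither the inclusion $\SZK\subseteq\cl{AM}$ nor the conversion of two-message proofs to public coins has a relativizing quantum analogue. Third, we prove the query lower bound behind these separations: constant-depth circuits of $\QMA$ gates need polynomial cost to test whether a phase state is maximally entangled.

The main technical result is an approximation theorem. After a random restriction, such a circuit, with its promises suitably randomized, agrees with a low-degree polynomial up to exponentially small error on every remaining input.
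\end{abstract}

\section{Introduction}

A statistical zero knowledge proof convinces a verifier while showing it almost nothing that it could not have generated alone. Fortnow and Aiello and H{\aa}stad \cite{For87,AH91} proved that the class $\SZK$ of problems with such proofs is contained in $\cl{AM}\cap\cl{coAM}$. Their argument relativizes. It implies that $\SZK$ can be hard only if $\cl{NP}$ is hard.

Watrous \cite{Wat02} introduced the quantum class $\QSZK$, and Kobayashi \cite{Kob03} its non-interactive subclass $\NIQSZK$. Much of the classical theory carries over. For example, $\QSZK$ has natural complete problems, is closed under complement, and has two-message proofs \cite{Wat02}. The Arthur--Merlin upper bound has never been carried over, and neither has its consequence that the class is easy whenever checkable witnesses are.

We show that both statements fail relative to a classical oracle. The next three subsections present the results in three groups, all of which come from one approximation theorem.

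\subsection{Group 1: $\QSZK$ Beyond the $\QMA$ Hierarchy}

\noindent\textbf{Motivation.} Complete problems for $\QSZK$ include basic questions about efficiently preparable states, such as estimating their trace distance or their entropy. Would these questions become easy if we could solve every problem in $\QMA$? Proving that they would not requires separating $\PT$ from $\cl{PSPACE}$, so we ask for an oracle.

\medskip\noindent\textbf{Additional Context.} Bouland, Chen, Holden, Thaler and Vasudevan \cite{BCH+17} answered a question of Watrous with an oracle relative to which $\SZK$, and therefore $\QSZK$, is not in $\PP$. Their hard problem is classical and lies in $\cl{AM}$. Raz and Tal \cite{RT22} gave an oracle relative to which $\BQP$, and therefore $\QSZK$, is not in the polynomial hierarchy. Both hard problems lie in the hierarchy
$\QMAH=\QMA\cup\QMA^{\QMA}\cup\cdots$
studied by Aaronson, Ingram and Kretschmer \cite{AIK22}. This hierarchy is the natural candidate to contain $\QSZK$ in the way that $\cl{PH}$ contains $\SZK$.

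\medskip\noindent\textbf{Our Results.} We rule out every relativizing inclusion of this kind.

\begin{theo}\label{thm:main}
There is a classical oracle $\Or$ such that $\PT^\Or=\QMA^\Or=\QMAH^\Or$ and $\NIQSZK^\Or\not\subseteq\PT^\Or$. In particular, $\QSZK^\Or\not\subseteq\QMAH^\Or$.
\end{theo}

\subsection{Group 2: Limitations of Classical Public Coins}

\noindent\textbf{Motivation.} Classically, private coins add no power to two-message proofs \cite{GS86}. The quantum question is whether $\QIP(2)=\QAM$. In a $\QAM$ proof, the verifier sends a uniformly random string and the prover answers with a quantum state.

\medskip\noindent\textbf{Additional Context.} Marriott and Watrous \cite{MW05} showed that classical public coins suffice for quantum proofs with three messages. Kobayashi, Le Gall and Nishimura \cite{KLN19} studied the two-message class $\cl{qq}$-$\QAM$, in which the verifier sends halves of EPR pairs. It contains $\NIQSZK$ and lies between $\QAM$ and $\QIP(2)$. To our knowledge, no classical oracle separating $\QAM$ from $\QIP(2)$ was known.

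\medskip\noindent\textbf{Our Results.} Relative to our oracle, shared EPR pairs are strictly more useful than shared random bits.

\begin{theo}\label{thm:qam}
Relative to the oracle of Theorem~\ref{thm:main}, none of $\NIQSZK$, $\QSZK$, $\cl{qq}$-$\QAM$ and $\QIP(2)$ is contained in $\QAM$.
\end{theo}

\subsection{Group 3: Query Complexity}

\noindent\textbf{Motivation and Context.} The query analogue of $\QMAH$ is a constant-depth circuit whose gates are $\QMA$ verifiers. Lower bounds for this model are known for functions of high sensitivity, such as parity \cite{AIK22}. Sensitivity cannot give our separation, because problems in $\QSZK$ are themselves insensitive to individual input bits. This is the reason that $\QSZK$ cannot solve unstructured search \cite{MW18}.

\medskip\noindent\textbf{Our Results.} The problem $\ME_N$ asks whether the state with amplitudes proportional to a given sign matrix with $N$ rows is very close to maximally entangled, or noticeably far from it.

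\begin{theo}\label{thm:query}
$\ME_N$ has an $\NIQSZK$ protocol with a verifier and simulator running in time $\operatorname{polylog}N$. For every constant $r$, every $\QMA$ circuit of depth $r$ that computes $\ME_N$ has cost $N^{\Omega(1)}$.
\end{theo}

One natural target remains out of reach. We do not separate $\QSZK$ from $\cl{BP}\cdot\PP$, a class containing both $\QAM$ and $\PP$. See Section~\ref{sec:open}.

\subsection{Overview of Our Techniques}

\subsubsection{The Hard Instances (Proof Overview for Theorem~\ref{thm:query})}

A uniformly random wide sign matrix gives an almost maximally entangled state. To obtain no-instances, we bias its entries by a sum of $N/2$ random rank-one sign matrices, each scaled by $\eta\approx N^{-1/2}$. This places excess weight on a hidden subspace of dimension at most $N/2$.

We add the rank-one matrices one at a time, following the random walk method of Chattopadhyay, Hatami, Hosseini and Lovett \cite{CHHL19} and of Raz and Tal \cite{RT22}. The entries of a random rank-one sign matrix are $3$-wise independent. So one step changes the expectation of a bounded polynomial of polylogarithmic degree by about $\eta^4$, and the whole walk changes it by about $1/N$. To apply this to a circuit, we must approximate the circuit by a polynomial with error well below $1/N$, uniformly over small biases.

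\subsubsection{The Approximation Theorem}

A $\QMA$ gate computes a partial function, so we are free to choose its behavior outside the promise. We let it output a random bit whose bias is a fixed rational function of $Z=\Tr V^m+2^{-m}$, where $V$ is the acceptance operator. We call the result a soft circuit.

\begin{theo}[Informal]\label{thm:informal}
Consider a soft circuit of constant depth and cost $\Lambda$. After a random restriction that leaves a $1/\operatorname{poly}(\Lambda)$ fraction of the variables free, its acceptance probability is uniformly approximated by a polynomial of degree $\operatorname{poly}(\Lambda)$, with expected error $2^{-\Lambda}$.
\end{theo}

\noindent\textbf{Proof Sketch.} We use two properties of $Z$. It is a low-degree polynomial, and $Z^{1/m}$ has small fractional certificates. From the second property we derive a switching lemma: after a restriction, a shallow decision tree determines $Z^{1/m}$ to within a small additive error on \emph{every} remaining input. On each leaf, $Z$ is then nearly constant in the multiplicative sense. Hence $1/Z$ is a rapidly convergent geometric series in a low-degree polynomial, which gives exponential accuracy.

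The gate's output on a leaf is now a coin whose bias varies very little. Such a coin can be simulated by a variable that is usually fixed at random. This is exactly the form of restriction needed for the next layer, so the argument iterates.

\medskip\noindent\textbf{Comparison to Prior Work.} The restriction lemmas for quantum algorithms in \cite{AIK22,AB24} give Boolean approximators that are accurate on most inputs. We need accuracy on all inputs, because the walk introduces correlated biases. Our approximator is a polynomial, which retains the quantum part of the computation. The proof uses the hybrid argument \cite{BBBV97}, the trace-of-a-power device of \cite{MW05}, and H{\aa}stad's lemma \cite{Has86}. The counting in Lemma~\ref{lem:near} is in the spirit of Razborov's encoding argument \cite{Raz95} and the fragment method of Park and Pham \cite{PP24}.

\subsubsection{The Oracle (Proof Overview for Theorem~\ref{thm:main})}

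We write the answers to all $\QMA$ computations into the oracle itself, with quadratic padding. A polynomial-time machine then unfolds into a $\QMA$ circuit of constant depth, against which we diagonalize. This kind of encoding is standard; see \cite{AIK22}.

\subsection{Other Related Work}

Kretschmer \cite{Kre21} gave a unitary oracle relative to which $\BQP=\QMA$ and pseudorandom states exist. A classical oracle with $\PT=\cl{NP}$ and single-copy pseudorandom states appears in \cite{KQST23}. These results concern tasks with quantum inputs, whereas ours concerns a language. Comparing random phase matrices with ones of lower entanglement is also the theme of pseudoentanglement \cite{ABF+24}.

The main problem left open in \cite{BCH+17} was to prove communication lower bounds beyond the unbounded-error model. Such bounds were recently obtained from matrix rigidity by Cao, Qi and Wang \cite{CQW26} and by Kominers and Thaler (see \cite[Section 1.1]{Wun26}), building on a preprint of OpenAI. We do not use these results.

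\section{Technical Preliminaries}

Logarithms are to base two. Query inputs take values in $\pmo$, with $+1$ meaning ``accept''. We write $\TD$ for trace distance and $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ for fidelity. We use Uhlmann's theorem and the inequalities $1-F\le\TD\le\sqrt{1-F^2}$; see \cite{Wat18}.

\subsection{Complexity Classes}

\begin{defi}
A problem is in $\NIQSZK$ if it has a proof system of the following form. A polynomial-time quantum verifier shares EPR pairs with the prover and receives one quantum message. The completeness and soundness errors are negligible. On yes-instances, a polynomial-time quantum simulator produces the verifier's EPR halves together with the message, up to negligible trace distance.
\end{defi}

If the verifier creates the EPR pairs itself, such a protocol becomes a $\cl{qq}$-$\QAM$ protocol, a $\QIP(2)$ protocol, and an honest-verifier $\QSZK$ protocol. Honest-verifier $\QSZK$ equals $\QSZK$ \cite{Wat09}. These facts relativize.

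Let $\QMAH_1=\QMA$, let $\QMAH_{k+1}$ be $\QMA$ with an oracle for a promise problem in $\QMAH_k$, and let $\QMAH$ be the union of these classes. A machine that queries a promise problem must be correct for every extension of that problem to a language. In a relativized class, all machines also have access to the oracle.

We have $\QAM^\Or\subseteq\QMAH_2^\Or$ for every $\Or$. Indeed, parallel repetition reduces the error of a $\QAM$ protocol to $0.01$ \cite{MW05}. Then, by Markov's inequality, at least $97\%$ of the random strings give a $\QMA$ instance that satisfies the promise and has the correct answer.

\subsection{Polynomials and Random Restrictions}

For $f\colon\pmo^n\to\mathbb R$, let $\tilde f$ be its multilinear extension. For $z\in[-1,1]^n$, the value $\tilde f(z)$ is the expectation of $f$ on independent bits with means $z_i$. Define
\[
\err_D(f)=\min_{\deg q\le D}\ \max_{x\in\pmo^n}|f(x)-q(x)|.
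\]
We take approximating polynomials to be multilinear, so their error bound extends to $[-1,1]^n$.

A $p$-random set contains each coordinate independently with probability $p$. A $p$-random restriction $\rho$ leaves a $p$-random set free and fixes the other coordinates uniformly. Comparing the means of the coordinates gives
\begin{equation}\label{eq:restr}
\tilde f(z)=\Ex_\rho\Big[\widetilde{f|_\rho}(z/p)\Big]\qquad\text{for } z\in[-p,p]^n,
\end{equation}
where $f|_\rho$ ignores the fixed coordinates. We need two classical results.

\begin{theo}[H{\aa}stad \cite{Has86}; see {\cite[Section 4.4]{ODo14}}]\label{thm:hastad}
If $f$ is a DNF of width at most $W$ and $\rho$ is $p$-random, then $f|_\rho$ has decision tree depth at least $k$ with probability at most $(5pW)^k$.
\end{theo}

\begin{theo}[A.~A.~Markov]\label{thm:markov}
A real univariate polynomial $\varphi$ of degree at most $D$ satisfies $\max_{[-1,1]}|\varphi'|\le D^2\max_{[-1,1]}|\varphi|$.
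\end{theo}

\subsection{$\QMA$ Circuits}

A \emph{verifier} is a quantum query algorithm with a $w$-qubit witness. A query to $x$ applies $O_x|i,z\rangle=x_i|i,z\rangle$, where $x_0=1$ is a dummy bit. The verifier accepts a witness $\psi$ with probability $\langle\psi|V(x)|\psi\rangle$, where $0\preceq V(x)\preceq I$. If it makes $T$ queries, then the entries of $V(x)$ are polynomials of degree at most $2T$ \cite{BBC+01}.

\begin{defi}
A \emph{$\QMA$ circuit of depth $r$ and cost $T$} has at most $2^T$ gates, arranged in $r$ layers. Each gate is a verifier with at most $T$ witness qubits that makes at most $T$ queries to the inputs and to gates in lower layers. The output is given by a decision tree of depth at most $T$ on the inputs and gates.

A \emph{run} on $x$ assigns a bit to every gate so that, given the lower layers, a gate with $\|V\|\ge2/3$ gets $+1$ and a gate with $\|V\|\le1/3$ gets $-1$. Other gates may get either value. The circuit \emph{computes} a partial function if every run on every input in its domain gives the correct output.
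\end{defi}

\subsection{The Problem}

Let $N=2^\ell$. For $A\in\pmo^{N\times N^2}$, put
\[
|A\rangle=N^{-3/2}\sum_{i,j}A_{ij}|i\rangle|j\rangle,\qquad \varrho_A=AA^{\mathsf T}/N^3 .
\]
One query prepares $|A\rangle$, and $\varrho_A$ is its reduced state on the row register.

\begin{defi}[Maximal Entanglement]
For $\ell\ge100$, a matrix $A$ is a yes-instance of $\ME_N$ if $\TD(\varrho_A,I/N)\le N^{-1/4}$. It is a no-instance if $\TD(\varrho_A,I/N)\ge 1/(256\ell)$.
\end{defi}

\section{Polynomial Approximation for $\QMA$ Circuits}

This section proves the formal version of Theorem~\ref{thm:informal}.

\subsection{Soft Circuits}

A \emph{soft circuit} of depth $r$ and cost $T$ is defined like a $\QMA$ circuit, except that each gate also has an integer $m$ with $\max(2,w)\le m\le T$. Given the lower layers, the gates of a layer output independent bits, and a gate outputs $+1$ with probability
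\begin{equation}\label{eq:soft}
\pi=\frac34-\frac{2^{-m}}{2Z},\qquad\text{where } Z=\Tr V^m+2^{-m}.
\end{equation}
Let $P_C(x)$ be the probability that the soft circuit $C$ accepts $x$.

We will use the following observation twice. A query to a bit that is given by a decision tree of depth $d$ can be simulated with $2d$ queries, by computing the bit, applying the phase and uncomputing. This does not change the acceptance operator.

\begin{lemma}\label{lem:soften}
If a $\QMA$ circuit of depth $r$ and cost $T$ computes a partial function, then some soft circuit of depth $r$ and cost $O(T^2)$ computes it with error probability at most $0.01$.
\end{lemma}

\begin{proof}
Take $m=10T$. If $\|V\|\ge2/3$, then $2^{-m}/Z\le(3/4)^{10}$, so $\pi\ge0.7$. If $\|V\|\le1/3$, then $2^mZ\le1+2^T(2/3)^{10T}\le1.04$, so $\pi\le0.3$.

Replace every gate by $k=20T+101$ soft copies, and replace every query to it by the majority of the copies. By Hoeffding's inequality, these majorities fail to form a run with probability at most $2^Te^{-0.08k}<0.01$.
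\end{proof}

\subsection{Warm Up: A Single Gate}

\begin{defi}
A function $h\colon\pmo^n\to\mathbb R$ is \emph{$L$-certifiable} if for every $x$ there are weights $w_x(i)\ge0$ with sum at most $L$ such that
\[
h(y)\ge h(x)-\sum_{i:\,x_i\ne y_i}w_x(i)\qquad\text{for all } y.
\]
We write $w_x(S)=\sum_{i\in S}w_x(i)$.
\end{defi}

This is a one-sided, real-valued form of fractional certificate complexity.

\begin{lemma}\label{lem:hybrid}
For a $T$-query verifier and a fixed unit witness $\psi$, the function $a(x)=\langle\psi|V(x)|\psi\rangle$ is $8T^2$-certifiable.
\end{lemma}

\begin{proof}
Include the ancillas in $\psi$, and write $a(x)=\|\Pi U_x\psi\|^2$ with $\Pi$ a projector. Put $\phi=\Pi U_x\psi$. Expanding $\|\Pi U_y\psi-\phi\|^2\ge0$ gives
\[
a(y)\ge a(x)+2\operatorname{Re}\langle\phi,(U_y-U_x)\psi\rangle .
\]
Let $\psi_t$ and $\psi'_t$ be the states just before query $t$ on inputs $x$ and $y$. Let $\phi_t$ be obtained by running the computation on $x$ backwards from $\phi$ to just after query $t$. Let $S$ be the set where $x$ and $y$ differ, and let $\Pi_S$ project onto query indices in $S$. Put $s_1=\sum_t\|\Pi_S\psi_t\|$ and $s_2=\sum_t\|\Pi_S\phi_t\|$.

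Since $O_y-O_x=-2O_x\Pi_S$, telescoping gives $\|\psi'_t-\psi_t\|\le2\sum_{t'<t}\|\Pi_S\psi_{t'}\|$. Hence $\|\Pi_S\psi'_t\|\le2s_1$. Telescoping in the opposite order gives
\[
|\langle\phi,(U_y-U_x)\psi\rangle|=\Big|\sum_t\langle\phi_t,(O_y-O_x)\psi'_t\rangle\Big|\le4s_1s_2 .
\]
Therefore
\[
a(x)-a(y)\le4(s_1^2+s_2^2)\le4T\sum_t\big(\|\Pi_S\psi_t\|^2+\|\Pi_S\phi_t\|^2\big).
\]
Take $w_x(i)$ to be the last expression with $S=\{i\}$. These weights do not depend on $y$, and they sum to at most $8T^2$.
\end{proof}

\begin{lemma}\label{lem:gate}
For a soft gate with at most $T$ queries, $h=Z^{1/m}$ takes values in $[1/2,3]$ and is $24T^2$-certifiable.
\end{lemma}

\begin{proof}
Let $\hat V=V\oplus(1/2)$. This matrix has dimension at most $2^m+1\le3^m$, and $h=(\Tr\hat V^m)^{1/m}$. The range of $h$ follows.

Fix $x$. Choose an orthonormal eigenbasis $\psi_j$ of $\hat V(x)$ that respects the direct sum, with eigenvalues $\lambda_j$. Put $c_j=(\lambda_j/h(x))^{m-1}$. The vector $c$ has $\ell_{m/(m-1)}$ norm one, so $\sum_jc_j\le3$. By H\"older's inequality and the convexity of $t^m$,
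\[
h(y)\ge\sum_jc_j\langle\psi_j|\hat V(y)|\psi_j\rangle ,
\]
with equality at $y=x$. One summand is constant, and Lemma~\ref{lem:hybrid} applies to the others. Combine their weights with the coefficients $c_j$.
\end{proof}

\subsection{The Approximation Theorem}

The following switching lemma applies to every certifiable function. It matters that the tree depth depends only logarithmically on $1/\delta$.

\begin{lemma}[Switching Lemma]\label{lem:switch}
Let $K$ be an integer, and let $h\colon\pmo^n\to[0,3]$ be $K$-certifiable, with $n\le2^K$. Let $0<\delta\le1$, and suppose that $b=\lceil\log(10/\delta)\rceil\le K$. Put $p=(\delta/(240K^4))^2$, and let $\rho$ be $p$-random.

With probability at least $1-2^{-K}$, there is a decision tree of depth at most $3Kb$ on the free variables such that $h|_\rho$ varies by at most $\delta$ on each leaf.
\end{lemma}

Its proof is in Section~\ref{sec:switch}. We first derive the approximation theorem from it.

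\begin{theo}\label{thm:approx}
For every $r\ge0$ there is an integer $a=a(r)\ge1$ with the following property. Let $\Lambda\ge2$ be an integer, and let $C$ be a soft circuit of depth $r$ and cost $\Lambda$ with at most $2^\Lambda$ inputs. If $\rho$ is $\Lambda^{-a}$-random, then
\[
\Ex_\rho\big[\err_{\Lambda^a}(P_C|_\rho)\big]\le2^{-\Lambda}.
\]
\end{theo}

\begin{proof}
We use induction on $r$. For $r=0$ the circuit is a decision tree, and $a=1$ works. Let $r\ge1$ and $a'=a(r-1)$.

Restricting further or raising the degree cannot increase the error. Also, the statement for $\Lambda^c$ implies the statement for $\Lambda$, with the exponent multiplied by $c$. So we may assume that $\Lambda$ exceeds a constant depending on $r$. It suffices to obtain a restriction probability $\Lambda^{-O(1)}$ and a degree $\Lambda^{O(1)}$. Set
\[
\Lambda'=\Lambda^5,\qquad p'=(\Lambda')^{-a'},\qquad D'=(\Lambda')^{a'},\qquad \delta=\frac{p'}{8\Lambda},\qquad K=24\Lambda^2 .
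\]

\noindent\textbf{Switching the bottom layer.} In Lemma~\ref{lem:switch} we have $b=O(\log\Lambda)$. Thus $b\le K$ and $3Kb<\Lambda^3$ for large $\Lambda$. Take a $p_0$-random restriction $\rho$, where $p_0=(\delta/(240K^4))^2$.

By Lemmas~\ref{lem:gate} and~\ref{lem:switch}, except with probability $2^{\Lambda-K}\le2^{-\Lambda-1}$, every bottom gate has a tree of depth less than $\Lambda^3$ on whose leaves $Z^{1/m}$ varies by at most $\delta$. Fix such a $\rho$. From now on, $x$ ranges over the inputs consistent with $\rho$.

\medskip\noindent\textbf{One coin for each leaf.} Fix a bottom gate and a leaf $\tau$ of its tree. Let $x^\tau$ be $x$ with the variables on the path to $\tau$ overwritten by their values on that path. Let $Z^*$ be the maximum of $Z$ on the leaf, and define
\[
u(x)=1-\frac{Z(x^\tau)}{Z^*},\qquad \beta=\frac{2^{-m}}{2Z^*}\in(0,1/2].
\]
Then $u$ is a polynomial of degree at most $2\Lambda^2$. Since $Z^{1/m}\ge1/2$, we have
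\[
0\le u\le1-(1-2\delta)^m\le2m\delta\le p'/4 .
\]
By \eqref{eq:soft},
\[
\pi(x^\tau)=\frac34-\beta-\frac{\beta u}{1-u}=\frac12(1-2\beta)+\frac12\cdot\frac{1+\mu(x)}2,
\qquad\text{where }\mu=-\frac{4\beta u}{1-u}.
\]
So a bit that equals $+1$ with probability $\pi(x^\tau)$ can be generated as follows. With probability $1/2$, use a \emph{constant}, equal to $+1$ with probability $1-2\beta$. Otherwise, use a \emph{coin variable} of mean $\mu(x)$.

We have $|\mu|\le p'$. The truncation $\hat\mu=-4\beta\sum_{j=1}^{\Lambda'}u^j$ is a polynomial satisfying
\begin{equation}\label{eq:trunc}
|\hat\mu|\le p',\qquad|\mu-\hat\mu|\le p'4^{-\Lambda'},\qquad\deg\hat\mu\le2\Lambda^2\Lambda'.
\end{equation}

\noindent\textbf{Removing the layer.} Generate these bits independently for all bottom gates and leaves. Let $\sigma$ record which bits are constants, together with their values. The distribution of $\sigma$ does not depend on $x$.

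Replace each bottom gate by the procedure that follows its tree and returns the bit at the leaf reached. At that leaf $x^\tau=x$, so the joint distribution of the gate outputs is unchanged. This gives a soft circuit $C_\sigma$ of depth $r-1$, whose inputs are the free bits of $x$ and the coin variables. Its cost is at most $2\Lambda^4\le\Lambda'$, and it has at most $2^\Lambda+2^{\Lambda+\Lambda^3}\le2^{\Lambda'}$ inputs. Writing $\mu(x)$ for the vector of all coin means, we get
\[
P_C(x)=\Ex_\sigma\big[\tilde P_{C_\sigma}(x,\mu(x))\big].
\]

\noindent\textbf{Applying the induction hypothesis.} Let $\rho'=(\rho'_x,\rho'_c)$ be a $p'$-random restriction of the inputs of $C_\sigma$, split into its $x$ part and its coin part. Put $G=P_{C_\sigma}|_{\rho'}$. Fix $\rho'_x$ and apply \eqref{eq:restr} to the coin variables. For every $x$ consistent with $\rho'_x$,
\[
P_C(x)=\Ex_{\sigma,\rho'_c}\big[\tilde G(x,\mu(x)/p')\big].
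\]
The function $\tilde G$ is $1$-Lipschitz in each coordinate on the solid cube. By \eqref{eq:trunc}, replacing $\mu$ with $\hat\mu$ changes the right side by at most $2^{\Lambda'}4^{-\Lambda'}=2^{-\Lambda'}$.

Next, replace $\tilde G$ by its best approximation of degree $D'$. The point $(x,\hat\mu(x)/p')$ lies in the solid cube, so this costs at most $\err_{D'}(G)$. The result is a polynomial in $x$ of degree at most $D=2\Lambda^2\Lambda'D'$. Hence
\[
\err_D(P_C|_{\rho\rho'_x})\le2^{-\Lambda'}+\Ex_{\sigma,\rho'_c}[\err_{D'}(G)].
\]
By induction, the average of the right side over $\rho'_x$ is at most $2\cdot2^{-\Lambda'}\le2^{-\Lambda-1}$. The excluded restrictions $\rho$ contribute at most another $2^{-\Lambda-1}$. Finally, $\rho\rho'_x$ is $p_0p'$-random, and both $1/(p_0p')$ and $D$ are $\Lambda^{O(1)}$.
\end{proof}

\subsection{Proof of the Switching Lemma}\label{sec:switch}

Write $x^S$ for $x$ with the bits in $S$ flipped. We first show that the maximum of $h$ on a sparse random subcube is almost attained near a random point of that subcube.

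\begin{lemma}\label{lem:near}
Let $h$ be $K$-certifiable on $n\le2^K$ variables. Let $\alpha>0$, let $k\ge1$ be an integer, and let $p\le\alpha/(11K(K+1))$. Choose a uniform point $U$ and an independent $p$-random set $J$.

With probability at least $1-4^{-k}$, every $J'\subseteq J$ has a subset $S$ with $|S|\le k$ and
\[
h(U^S)\ge\max_{E\subseteq J'}h(U^E)-\alpha .
\]
\end{lemma}

\begin{proof}
Put $\theta=\alpha/(K+1)$ and $\kappa_j=\theta/(k2^j)$ for $0\le j\le K$. Call a set $S$ \emph{$j$-critical at $U$} if $w_{U^S}(i)\ge\kappa_j$ for every $i\in S$.

The pair $(U,S)$ is determined by $(U^S,S)$. At any point, at most $K/\kappa_j$ coordinates have weight at least $\kappa_j$. So, for $s>k2^j$, the probability that $J$ contains a $j$-critical set of size $s$ is at most
\[
\binom{\lfloor K/\kappa_j\rfloor}{s}p^s\le\Big(\frac{eKp}{\kappa_js}\Big)^s\le\Big(\frac{eKp}{\theta}\Big)^s\le4^{-s}.
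\]
Summing over $j$ and $s>k2^j$ gives at most $4^{-k}$. Assume from now on that, for each $j$, every $j$-critical subset of $J$ has size at most $k2^j$.

Fix $J'\subseteq J$. Let $S_j\subseteq J'$ maximize $h(U^S)-\kappa_j|S|$, and let $\Phi_j$ be the maximum. For $i\in S_j$, optimality gives
\[
w_{U^{S_j}}(i)\ge h(U^{S_j})-h(U^{S_j\setminus\{i\}})\ge\kappa_j .
\]
Thus $S_j$ is $j$-critical, and $|S_j|\le k2^j$. Using $S_{j+1}$ as a candidate at level $j$ gives
\[
\Phi_{j+1}\le\Phi_j+\kappa_{j+1}|S_{j+1}|\le\Phi_j+\theta .
\]
Also $\max_{E\subseteq J'}h(U^E)\le\Phi_K+\kappa_Kn\le\Phi_K+\theta$. This maximum is therefore at most $\Phi_0+(K+1)\theta\le h(U^{S_0})+\alpha$. Take $S=S_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Note that $K\ge b\ge4$. Set
\[
\alpha=\frac\delta3,\qquad d=3Kb,\qquad k=4K^2,\qquad k_1=8K^3,\qquad W=\frac{Kk_1}{\alpha},\qquad p_1=\frac1{10W}.
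\]
Then $p=p_1^2$, $k\ge d+K+2$, and $k_1\ge k(K+2)$.

Choose a uniform point $U$ and an independent $p_1$-random set $J_1$. Form $J$ by keeping each element of $J_1$ with probability $p_1$. Let $\rho_1$ and $\rho$ fix the coordinates outside $J_1$ and $J$, respectively, according to $U$. Then $\rho$ is $p$-random. Given $\rho_1$, it is a $p_1$-random restriction of the variables in $J_1$. Given both restrictions, $U$ is uniform in the subcube of $\rho$.

\medskip\noindent\textbf{Light points.} For a point $y$, let $H(y)=\{i:w_y(i)>\alpha/k_1\}$, so that $|H(y)|\le W$. Call $y$ \emph{light} if $w_y(J_1\setminus H(y))\le\alpha$.

For fixed $y$, the variable $\xi=(k_1/\alpha)\,w_y(J_1\setminus H(y))$ is a sum of independent terms in $[0,1]$. Its mean is at most $p_1W=0.1$. Hence $\Ex e^\xi\le e^{0.1(e-1)}<1.2$, and
\begin{equation}\label{eq:light}
\Pr_{J_1}[y\text{ is not light}]\le1.2e^{-k_1}\le2^{-k_1}.
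\end{equation}

\noindent\textbf{Construction of the tree.} For $x$ in the subcube of $\rho_1$, define
\[
g(x)=\max\Big(\{0\}\cup\{h(y)-\alpha:\ y\text{ is light, consistent with }\rho_1,\text{ and equal to }x\text{ on }H(y)\}\Big).
\]
Any $y$ in this maximum differs from $x$ only within $J_1\setminus H(y)$. Thus $g\le h$ throughout the subcube. At every light point $y$ of the subcube, $g(y)\ge h(y)-\alpha$.

The function $g$ depends only on $\rho_1$. For each $j\ge1$, the predicate $g\ge j\alpha$ is a DNF of width at most $W$. Moreover, $\lfloor g/\alpha\rfloor$ lies in a range of at most $10/\delta\le2^b$ integers. By Theorem~\ref{thm:hastad}, except with probability $2^{b-3K}\le2^{-K-1}$, all these predicates have decision trees of depth at most $3K$ under $\rho$. Binary search then computes $\lfloor g/\alpha\rfloor$ with a tree of depth at most $d$.

\medskip\noindent\textbf{Every leaf contains a typical point.} Call $U$ \emph{typical} for $(J_1,J)$ if the conclusion of Lemma~\ref{lem:near} holds and every point within Hamming distance $k$ of $U$ is light. That lemma applies because $p\le p_1=\alpha/(80K^4)$. By \eqref{eq:light} and the independence of $U$ and $J_1$,
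\[
\Pr[U\text{ is not typical}]\le4^{-k}+(n+1)^k2^{-k_1}\le2^{1-k}.
\]
By Markov's inequality, except with probability $2^{d+1-k}\le2^{-K-1}$ over $(\rho_1,\rho)$, less than a $2^{-d}$ fraction of the subcube of $\rho$ is atypical. Every nonempty leaf occupies at least a $2^{-d}$ fraction, so it contains a typical point.

\medskip\noindent\textbf{Bounding the variation.} Suppose neither exceptional event occurs. Consider a leaf on which $\lfloor g/\alpha\rfloor=j$. On this leaf, $h\ge g\ge j\alpha$.

Take a typical point in the leaf, and let $J'$ be the set of variables still free in the leaf. Typicality gives a light point $y$ in the leaf with
\[
\max_{\text{leaf}}h\le h(y)+\alpha\le g(y)+2\alpha<(j+3)\alpha .
\]
So $h$ varies by at most $3\alpha=\delta$ on the leaf.
\end{proof}

\section{Query Separation Between $\NIQSZK$ and $\QMAH$}

We prove Theorem~\ref{thm:query}, starting with the upper bound. The protocol is the usual test for closeness to the maximally mixed state \cite{Kob03}.

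\begin{theo}\label{thm:easy}
$\ME_N$ has an $\NIQSZK$ protocol with running time $\operatorname{poly}(\ell)$ and all errors $2^{-\Omega(\ell)}$.
\end{theo}

\begin{proof}
Put $t=2^{16}\ell^3$. The parties share $\ell t$ EPR pairs, and the verifier treats its halves as $t$ row registers. The prover sends $t$ column registers. The verifier measures whether the joint state is $|A\rangle^{\otimes t}$ by inverting the preparation circuit.

The row registers are maximally mixed whatever the prover does. By Uhlmann's theorem, the maximum acceptance probability is $F(\varrho_A,I/N)^{2t}$. On a no-instance this is at most $(1-(256\ell)^{-2})^t\le e^{-\ell}$. On a yes-instance it is at least $1-2tN^{-1/4}$. In that case the optimal prover leaves the verifier with a state within trace distance $\sqrt{2t}\,N^{-1/8}$ of $|A\rangle^{\otimes t}$. The simulator outputs $|A\rangle^{\otimes t}$.
\end{proof}

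\subsection{The Hard Distributions}

Let $\mathcal U$ be uniform on $\pmo^{N\times N^2}$. Put
\[
M=N/2,\qquad\varepsilon=\frac1{32\ell},\qquad\eta=\sqrt{\varepsilon/M}.
\]
Choose independent uniform vectors $u_s\in\pmo^N$ and $v_s\in\pmo^{N^2}$ for $1\le s\le M$. Start with $X_0=0$. If all entries of $X_{s-1}$ lie in $[-1/2,1/2]$, put $X_s=X_{s-1}+\eta u_sv_s^{\mathsf T}$. Otherwise put $X_s=X_{s-1}$. All entries stay in $[-1,1]$. Let $\mathcal D$ be the distribution of a sign matrix whose entries, given $X_M$, are independent with means given by $X_M$.

\begin{lemma}\label{lem:promise}
With probability $1-o(1)$, a sample from $\mathcal U$ is a yes-instance and a sample from $\mathcal D$ is a no-instance.
\end{lemma}

\begin{proof}
\textbf{Yes-instances.} The diagonal entries of $\varrho_A$ equal $1/N$. Under $\mathcal U$, each off-diagonal entry has second moment $N^{-4}$. Hence $\Ex\|\varrho_A-I/N\|_F^2\le N^{-2}$, and Cauchy--Schwarz gives $\Ex\TD(\varrho_A,I/N)\le N^{-1/2}$. Apply Markov's inequality.

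\medskip\noindent\textbf{No-instances.} Let $X=\eta\sum_su_sv_s^{\mathsf T}$. By Hoeffding's inequality, a given entry of a given partial sum leaves $[-1/2,1/2]$ with probability at most $2e^{-1/(8\varepsilon)}=2e^{-4\ell}$. So $X_M=X$ except with probability $N^4e^{-4\ell}=o(1)$.

Given the $u_s$, the entries of a row of $X$ are independent. Each has second moment $\varepsilon$ and fourth moment at most $3\varepsilon^2$. By Chebyshev's inequality and a union bound, except with probability $8/N$,
\begin{equation}\label{eq:rows}
N^{-2}\sum_jX_{ij}^2\ge\varepsilon/2\qquad\text{for every } i.
\end{equation}

Fix vectors $u_s,v_s$ for which $X_M=X$ and \eqref{eq:rows} holds. Let $\Pi$ project onto the span of the $u_s$, and let $R\le N/2$ be its rank. Every column of $X$ lies in this span. So the $j$th column $A_j$ of $A$ satisfies
\[
\Ex\|\Pi A_j\|^2=\sum_iX_{ij}^2+\sum_i\Pi_{ii}(1-X_{ij}^2)=R+\sum_i(1-\Pi_{ii})X_{ij}^2 .
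\]
Now $\Tr(\Pi\varrho_A)$ is the average of the $N^2$ independent variables $\|\Pi A_j\|^2/N\in[0,1]$. By \eqref{eq:rows}, its mean is at least $R/N+\varepsilon/4$. By Chebyshev's inequality, it is at least $R/N+\varepsilon/8$ with probability $1-o(1)$. Since $\Tr(\Pi I/N)=R/N$, the trace distance is then at least $\varepsilon/8=1/(256\ell)$.
\end{proof}

\subsection{The Lower Bound}

\begin{lemma}\label{lem:step}
Let $C$, $\Lambda$ and $a$ be as in Theorem~\ref{thm:approx}, and let $C$ have $n$ inputs. Let $z\in[-1/2,1/2]^n$ and $0<\eta\le1/2$. Suppose $Y$ is a random vector in $[-\eta,\eta]^n$ with $\Ex\prod_{i\in S}Y_i=0$ whenever $1\le|S|\le3$. Then
\[
\big|\Ex\tilde P_C(z+Y)-\tilde P_C(z)\big|\le2^{1-\Lambda}+2\Lambda^{12a}\eta^4 .
\]
\end{lemma}

\begin{proof}
Put $D=\Lambda^a$ and $p=1/D$. We may assume that $2\eta\le p$, since otherwise the bound exceeds one.

Fix each coordinate $i$ to the sign of $z_i$ with probability $|z_i|$, independently. If the remaining coordinates have means $Y_i/(1-|z_i|)$, the overall mean vector is $z+Y$. If they have mean zero, it is $z$. Fixing inputs does not increase the depth or cost of $C$, and rescaling coordinates preserves the moment condition. It therefore suffices to treat $z=0$, with $Y$ supported in $[-2\eta,2\eta]^n$.

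By Theorem~\ref{thm:approx} and \eqref{eq:restr}, there is a multilinear $q$ of degree at most $D$ with $|q-\tilde P_C|\le2^{-\Lambda}$ on $[-p,p]^n$. In particular, $|q|\le2$ there. Let $q_{\le3}$ be the part of $q$ of degree at most three.

For $y\in[-2\eta,2\eta]^n$, consider $\varphi(t)=q(tpy/(2\eta))$ on $[-1,1]$. Four applications of Theorem~\ref{thm:markov} give $|\varphi^{(4)}|\le2D^8$. Taylor's theorem at $t=2\eta/p$ gives
\[
|q(y)-q_{\le3}(y)|\le\frac{2D^8}{24}\Big(\frac{2\eta}{p}\Big)^4\le2\Lambda^{12a}\eta^4 .
\]
The moment condition gives $\Ex q_{\le3}(Y)=q(0)$. Passing between $q$ and $\tilde P_C$ at $Y$ and at $0$ adds at most $2^{1-\Lambda}$.
\end{proof}

\begin{theo}\label{thm:fool}
Let $C$ be a soft circuit of depth $r$ and cost $\Lambda\ge3\ell$ on $\pmo^{N\times N^2}$. Then
\[
\big|\Ex_{\mathcal D}P_C-\Ex_{\mathcal U}P_C\big|\le 2\Lambda^{12a(r)}/N .
\]
\end{theo}

\begin{proof}
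A product of distinct entries of $u_sv_s^{\mathsf T}$ has nonzero expectation only if it uses each row and each column an even number of times. A nonempty product of this kind has at least four entries. So Lemma~\ref{lem:step} applies to each step of the walk, conditioned on the past, unless the walk has already stopped. A stopped walk contributes nothing.

The two expectations in the theorem are $\Ex\tilde P_C(X_M)$ and $\tilde P_C(X_0)$. Since $\eta^2\le1/N$, their difference is at most
\[
M\big(2^{1-\Lambda}+2\Lambda^{12a}\eta^4\big)\le N^{-2}+\Lambda^{12a}/N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
The upper bound is Theorem~\ref{thm:easy}. Suppose a $\QMA$ circuit of depth $r$ and cost $T$ computes $\ME_N$. By Lemmas~\ref{lem:soften} and~\ref{lem:promise}, a soft circuit of cost $\Lambda=O(T^2+\ell)$ distinguishes $\mathcal U$ from $\mathcal D$ with advantage at least $0.98-o(1)$. Theorem~\ref{thm:fool} gives $T=\Omega(N^{1/(24a(r))})$.
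\end{proof}

\section{$\PT^\Or=\QMA^\Or\ne\NIQSZK^\Or$}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:qam}]
\textbf{The form of the oracle.} For each $\ell\ge100$, the strings of length $3\ell+1$ that begin with $0$ encode a matrix $A_\ell$. This matrix will satisfy the promise of $\ME_{2^\ell}$. Let
\[
L=\{1^\ell:\ell\ge100\text{ and }A_\ell\text{ is a yes-instance}\}.
\]
By Theorem~\ref{thm:easy}, $L\in\NIQSZK^\Or$.

Strings $z$ that begin with $1$ encode padded descriptions of oracle verifier circuits. We require that the circuit encoded by $z$ has at most $\sqrt{|z|}$ gates and qubits, and queries only strings of length at most $\sqrt{|z|}$. We impose the following rule.
\begin{quote}
$(*)$ If the maximum acceptance probability of this verifier is at least $2/3$, then $z\in\Or$. If it is at most $1/3$, then $z\notin\Or$.
\end{quote}
The verifier queries only strings shorter than $z$, so $(*)$ can always be met by proceeding in order of length. Strings that encode neither a matrix entry nor a verifier are not in $\Or$.

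\medskip\noindent\textbf{The collapse.} By $(*)$, every promise problem in $\QMA^\Or$ has an extension in $\PT^\Or$: construct the verifier circuit, pad its description, and query it. Suppose the same holds for $\QMAH_k^\Or$. A verifier at level $k+1$ is correct for every extension of its oracle problem, so we may give it the extension in $\PT^\Or$. It then becomes a $\QMA^\Or$ verifier. By induction, $\QMAH^\Or=\PT^\Or$. In particular, $\QAM^\Or=\PT^\Or$.

\medskip\noindent\textbf{Diagonalization.} Enumerate the clocked deterministic polynomial-time oracle machines. Before each stage, the oracle has been fixed up to some finite length. For the next machine $\mathcal M$, choose $r$ such that it runs in time at most $\ell^{2^r}$ on $1^\ell$ for all $\ell\ge100$. Choose $\ell$ sufficiently large, and larger than all lengths fixed so far.

Consider the undecided matrices other than $A_\ell$ whose addresses have length at most $\ell^{2^r}$. Set each to a row of repeated Hadamard matrices, which is a yes-instance. Fix the remaining verifier strings of length at most $\ell$ in accordance with $(*)$. These do not depend on $A_\ell$.

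For $1\le j\le r$, place the verifier strings $z$ with $\ell^{2^{j-1}}<|z|\le\ell^{2^j}$ in layer $j$. Each queries only fixed bits, entries of $A_\ell$, and strings in lower layers. With $\mathcal M(1^\ell)$ as the output tree, they form a $\QMA$ circuit of depth $r$ and cost $\ell^{2^r}+1$ on the input $A_\ell$. Its runs are exactly the ways of satisfying $(*)$ on these layers.

By Theorem~\ref{thm:query}, this circuit does not compute $\ME_{2^\ell}$. So there are a matrix $A_\ell$ satisfying the promise and a run on which $\mathcal M$ errs. Fix them, which determines the oracle up to length $\ell^{2^r}$, and go to the next stage.

The resulting oracle satisfies $(*)$ and has $L\notin\PT^\Or$. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:qam} follows because $L$ belongs to all four classes listed there.
\end{proof}

\section{Additional Consequences}

\subsection{Consequences in Structural Complexity}

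Relative to our oracle, $\BQP$, $\SZK$ and $\cl{PH}$ all equal $\PT$, and so does any finite tower of them. Thus $\QSZK$ is not contained in $\BQP^{\SZK}$ or $\cl{PH}^{\BQP}$. In particular, there is no relativizing reduction from quantum to classical statistical zero knowledge, even if the reduction is quantum and adaptive.

\subsection{Consequences for Entropy Estimation}

The Shannon entropy of an efficiently samplable distribution can be certified from above and from below by Arthur--Merlin protocols. For von Neumann entropy, black-box certification fails in both directions.

By Fannes' inequality, a yes-instance of $\ME_N$ has $S(\varrho_A)\ge\ell-2^{-\Omega(\ell)}$. By the quantum Pinsker inequality, a no-instance has $S(\varrho_A)\le\ell-\Omega(1/\ell^2)$. Taking $O(\ell^2)$ copies makes the gap at least one. Theorem~\ref{thm:fool} bounds the advantage in absolute value, so it applies to the problem and to its complement. Hence no black-box $\QMAH$ procedure, and in particular no $\QAM$ protocol, certifies either upper or lower bounds on the entanglement entropy of an efficiently preparable state to within one bit.

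\section{Open Problems}\label{sec:open}

The main question we leave open is whether some classical oracle separates $\QSZK$ from $\cl{BP}\cdot\PP$. This would strengthen both Theorem~\ref{thm:qam} and the separation of $\QSZK$ from $\PP$ that follows from \cite{BCH+17}. Our distributions cannot do this, because the degree-four polynomial $\Tr\varrho_A^2$ distinguishes them. One would need two spectra with many matching moments and different entropies, along with a lower bound against polynomial threshold functions.

We have not optimized the exponent in Theorem~\ref{thm:query}. What is the true $\QAM$ query complexity of $\ME_N$? Finally, does the separation of $\QSZK$ from $\QAM$ hold in communication complexity, where random restrictions are unavailable?

\end{document}
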